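\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bG}{\mathbf G}
\newcommand{\bg}{\mathbf g}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\OS}{\mathcal O_S}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\ray}{ray}

\title[Divergence and fillings of $S$-arithmetic groups]{Linear divergence and Euclidean fillings for all higher rank $S$-arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
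Let $\Gamma$ be an $S$-arithmetic subgroup of an absolutely almost simple group over a global field of any characteristic, of total rank $r\ge2$. We prove that $\Gamma$ has linear divergence. This proves the conjecture of Dru\c tu, Mozes and Sapir on higher rank lattices. We also prove that below the rank the higher divergence and filling functions of $\Gamma$ are Euclidean and fillings are undistorted. Finally, the complement of a point in any asymptotic cone of $\Gamma$ is $(r-2)$-connected and not $(r-1)$-connected.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global field and $S$ a finite nonempty set of places containing the archimedean ones. Let $\bG$ be a connected, absolutely almost simple $K$-group and $\Gamma<\bG(K)$ an $S$-arithmetic subgroup. We assume throughout that
\[
r=\sum_{v\in S}\operatorname{rank}_{K_v}\bG\ \ge 2 .
\]
The group $\Gamma$ is a finitely generated lattice in $G=\prod_{v\in S}G_v$, where $G_v=\bG(K_v)$. Let $X$ be the product of the symmetric spaces and Bruhat--Tits buildings of the $G_v$. It is a proper CAT(0) space on which $G$ acts properly and cocompactly.

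\subsection*{Previous results}
Dru\c tu, Mozes and Sapir \cite{DMS} conjectured that every irreducible lattice in a higher rank semisimple Lie group has linear divergence. Equivalently, no asymptotic cone of such a lattice has a cut-point. The cocompact case follows from \cite{KL}. In \cite{DMS} linear divergence is proved in $\mathbb Q$-rank one, and for $\SL_n(\OS)$, $n\ge3$, over number fields. In positive characteristic, Caprace, Dahmani and Guirardel \cite{CDG} proved it for twin building lattices, such as Chevalley groups over $\mathbb F_q[t,t^{-1}]$, and Le Boudec \cite{LB} proved it for $\SL_n(\OS)$.

In higher dimensions, Bux and Wortman \cite{BW} conjectured that fillings in $\Gamma$ of dimension less than $r$ are undistorted relative to $X$, and hence satisfy Euclidean isoperimetric inequalities; see also \cite{BEW}. Leuzinger and Young \cite{LY} proved this when all places in $S$ are archimedean. They suggested that their methods might extend to other $S$, at least in characteristic zero. For general $S$, Bestvina, Eskin and Wortman \cite{BEW} obtained polynomial bounds in dimensions less than $|S|$. Young \cite{Y} obtained Euclidean bounds for certain groups of $K$-rank one. Sauer and Weis \cite{SW} recently obtained further polynomial bounds, for instance up to dimension $n-2$ for $\SL_n(\mathbb Z[1/p])$. They list even polynomiality up to dimension $r-1$ as open \cite[Conjecture 8.1]{SW}.

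\subsection*{New results}
The following theorems have no restriction on the characteristic, the type, the $K$-rank or the set $S$.

\begin{main}\label{A}
The group $\Gamma$ has linear divergence. That is, for a word metric $d_\Gamma$ there are $C,\delta>0$ such that for all $a,b,c\in\Gamma$, some path from $a$ to $b$ of length at most $Cd_\Gamma(a,b)$ avoids the ball about $c$ of radius $\delta\, d_\Gamma(c,\{a,b\})-C$.
\end{main}

By Margulis' arithmeticity theorem \cite{M}, this applies to every irreducible lattice in a connected semisimple Lie group with finite centre, no compact factors and real rank at least two. So the conjecture of \cite{DMS} holds. The main theorem of \cite{LB} is the case $\bG=\SL_n$, $\operatorname{char}K>0$.

The group $\Gamma$ is of type $F_{r-1}$ \cite{BS,BKW}. Fix an $(r-2)$-connected simplicial complex $Y$ with a free cocompact $\Gamma$-action, give it the standard path metric, and fix an equivariant Lipschitz map $\iota:Y\to X$. To measure fillings in $X$ we use the complex $X_R$ with vertex set $Y^{(0)}\sqcup X$, in which a finite set spans a simplex when its image in $X$ has diameter at most $R$. For large $R$ it contains $Y$. Chains have integer coefficients and $\|\cdot\|$ is the $\ell^1$-norm. We write $\FV_Y(z)$ and $\FV_{X_R}(z)$ for the least norm of a chain with boundary $z$ in the indicated complex.

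\begin{main}\label{B}
Let $r\ge3$ and $1\le k\le r-2$. There are $C,q,\delta>0$ such that the following hold.
\begin{enumerate}
\item For each large $R$ there is $C_R$ with $\FV_Y(z)\le C_R\FV_{X_R}(z)$ for all $k$-cycles $z$ in $Y$.
\item Every $k$-cycle $z$ in $Y$ bounds a chain of norm at most $C\|z\|^{(k+1)/k}$. If $c\in Y$ and $\rho=d(c,\supp z)\ge C\log^q(2+\|z\|)$, this chain can be chosen outside $B(c,\delta\rho)$.
\item For every $c\in Y$ and all large $\rho$ there is a $k$-cycle $z$ outside $B(c,\rho)$ with $\|z\|\le C\rho^k$ and $\FV_Y(z)\ge\rho^{k+1}/C$.
\item The Dehn function of $\Gamma$ is quadratic.
\end{enumerate}
\end{main}

Part (1) is the undistortion conjectured by Bux and Wortman. By (2) and (3), the filling function for $k$-cycles of norm $V$ grows like $V^{(k+1)/k}$. The $k$-th divergence of \cite{ABDDY}, which is the cost of filling outside $B(c,\delta\rho)$ the $k$-cycles of norm $O(\rho^k)$ lying outside $B(c,\rho)$, grows like $\rho^{k+1}$. For example, $\SL_n(\mathbb F_q[t])$ has quadratic Dehn function for $n\ge4$, and $\SL_n(\mathbb Z[1/p])$ has Euclidean fillings up to dimension $2n-3$. When $S$ is archimedean, the statements that do not involve avoiding a ball are those of \cite{LY}. The range of $k$ cannot be enlarged in general \cite{BW,LY}. We do not study fillings of dimension $r$.

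\begin{main}\label{C}
Let $Z$ be an asymptotic cone of $\Gamma$, let $E\subset Z$ be separable, and let $1\le m\le r-1$. Every continuous map $\partial[0,1]^m\to Z$ has a continuous extension to $[0,1]^m$ that sends the open cube into $Z\setminus E$. If the map is $\lambda$-Lipschitz, $\lambda>0$, the extension can be taken $C\lambda$-Lipschitz. In particular $Z\setminus E$ is $(r-2)$-connected. For every $z\in Z$, the space $Z\setminus\{z\}$ is not $(r-1)$-connected.
\end{main}

\subsection*{Method}
Two central ideas come from Leuzinger and Young \cite{LY}. One is to push a filling far out along random rays, where it lies near $\Gamma$. The other is to bootstrap a polynomial bound to a sharp one. In place of their estimates on random flats we prove an estimate for \emph{any} Borel equivariant construction (Lemma \ref{equiv}). It needs no smoothness and no spectral gap, it holds over all global fields, and it also shows that the random point avoids a prescribed ball. Its input is the non-divergence argument of Kleinbock and Margulis \cite{KM}.

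\subsection*{Conventions}
The letter $C$ denotes large constants, and $\alpha,\delta,\kappa$ denote small positive ones. They depend only on the fixed data and may change from line to line. Fix a vertex $y_0\in Y$ and put
\[
o=\iota(y_0),\qquad |g|=d(o,go),\qquad h(x)=d(x,\Gamma o),\qquad h(g)=h(go)
\]
for $g\in G$ and $x\in X$. We use the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}, valid in every characteristic: the orbit map $\Gamma\to X$, and hence $\iota$, is a quasi-isometric embedding. For standard facts on algebraic and arithmetic groups see \cite[Chapter I]{M}.

\section{Non-divergence}

\begin{prop}\label{nd}
There are constants $C_0,L_0$ and, for each $D\ge1$, a probability measure $\nu_D$ on $G$ with the following properties.
\begin{enumerate}
\item[(a)] $|z^{-1}\omega z|\le C_0$ whenever $\omega\in\supp\nu_D$ and $|z|\le D$.
\item[(b)] If $x,g\in G$, $h(x)\le D$ and $|g|\ge L_0D$, then $\nu_D\{\omega:h(x\omega g)>t\}\le Ce^{-\alpha t}$ for all $t\ge0$.
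\item[(c)] If $x,g\in G$ and $|g|\ge L_0D$, then $\nu_D\{\omega:|x\omega g|\le\delta|g|\}\le Ce^{-\alpha|g|}$.
\end{enumerate}
\end{prop}

\subsection*{Heights}
Fix a nontrivial absolutely irreducible $K$-representation $\pi:\bG\to\SL_N$. One may take the one whose highest weight is the sum of the positive roots; it is defined over $K$ by \cite[Th\'eor\`eme 3.3]{T}. The morphism $\pi$ is finite, so it is proper on each $G_v$. Passing to a subgroup of finite index, which does not affect the theorems, we assume $\pi(\Gamma)\subset\SL_N(\OS)$. We let $\bG$ act through $\pi$ on the right on row vectors and their exterior powers.

Let $A_v$ be the group of $K_v$-points of a maximal $K_v$-split torus. The Cartan decomposition gives $G_v=\Omega_vA_v\Omega_v$ with $\Omega_v$ compact. For $a\in A_v$, the number $1+|a|$ is comparable to $1+\max_\chi\log|\chi(a)|_v$, where $\chi$ runs over the roots. In particular
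\begin{equation}\label{norm}
\log\|\pi(g)^{\pm1}\|\le C(1+|g|)\qquad(g\in G_v).
\end{equation}

On $\bigwedge^iK_v^N$ use the Euclidean or Hermitian norm if $v$ is archimedean, and the maximum norm otherwise. Let $e_v=2$ for complex $v$ and $e_v=1$ otherwise, with absolute values normalised so that $\prod_v|\cdot|_v^{e_v}=1$ on $K^\times$. For $x\in G$ and a subspace $W\subset K^N$ put
\[
H_x(W)=\prod_{\text{all }v}\|wx_v\|_v^{e_v},\qquad \dep(x)=\sup_W\bigl(-\log H_x(W)\bigr).
\]
Here $w$ is the wedge of a basis of $W$, and $x_v=1$ for $v\notin S$. We have $H_x(0)=H_x(K^N)=1$. Hadamard's inequality modulo $W\cap W'$, applied at each place, gives
\begin{equation}\label{submod}
H_x(W\cap W')\,H_x(W+W')\le H_x(W)\,H_x(W').
\end{equation}
Also $H_1(W)\ge1$, and $H_{\gamma x}(W)=H_x(W\gamma)$ for $\gamma\in\Gamma$. With \eqref{norm} this gives
\begin{equation}\label{deph}
0\le\dep(x)\le C(1+h(x)).
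\end{equation}

Conversely, $h$ is bounded on each set $\{\dep\le t\}$. Indeed, on this set $\prod_{v\in S}\|wx_v\|^{e_v}\ge e^{-t}$ for all nonzero $w\in\OS^N$. By Mahler's criterion the set has relatively compact image in $\SL_N(\OS)\backslash\prod_{v\in S}\SL_N(K_v)$. The map from $\Gamma\backslash G$ to this space is proper, because $\pi$ is proper and $\Gamma$ is a lattice \cite[Theorem 1.13]{Ra}.

\subsection*{Polynomial perturbations}
If $\bG$ is $K_v$-isotropic, the unipotent radicals of two opposite minimal parabolic $K_v$-subgroups generate $\bG$, and as $K_v$-varieties they are affine spaces. A long enough product of them gives a dominant $K_v$-morphism $\varphi_v:\mathbb A^{d_v}\to\bG$ with $\varphi_v(0)=1$. If $\bG$ is $K_v$-anisotropic, take $d_v=0$ and $\varphi_v=1$. Put $\varphi=(\varphi_v):\prod_{v\in S}K_v^{d_v}\to G$.

Treat each complex coordinate as two real ones. A \emph{box of generation $j\ge0$} is a product of half-open dyadic intervals of length $2^{-j}$ in the real coordinates and of cosets of $\mathfrak p_v^j$ in the others, where $\mathfrak p_v$ is the maximal ideal. Each box splits into a fixed number of children, of equal Haar measure $\mu$. Let $Q^j=\prod_vQ_v^j$ be the box of generation $j$ containing $0$.

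Consider a nonzero function $\psi(y)=\mathrm{const}\cdot\prod_{v\in S}\|P_v(y_v)\|^{e_v}$, where the constant is positive and the $P_v$ are vector-valued polynomials of bounded degree. For every box $Q$ and $\varepsilon>0$,
\begin{equation}\label{good}
\mu\{y\in Q:\psi(y)<\varepsilon\sup\nolimits_Q\psi\}\le C\varepsilon^\alpha\mu(Q).
\end{equation}
This follows by applying to each factor the sublevel estimate for polynomials over a local field of any characteristic \cite[Section 3]{KM}, \cite{KT}. Taking $\varepsilon$ to be a small constant, we get
\begin{equation}\label{child}
\sup\nolimits_{Q'}\psi\ge C^{-1}\sup\nolimits_Q\psi\quad\text{for each child $Q'$ of $Q$.}
\end{equation}

\begin{lem}\label{expand}
For $v\in S$, $0<i<N$, decomposable $w\in\bigwedge^iK_v^N$ and $g\in G_v$,
\[
\sup_{y\in Q_v^0}\|w\varphi_v(y)g\|\ge C^{-1}e^{\kappa|g|}\|w\|.
\]
\end{lem}

\begin{proof}
This is clear if $G_v$ is compact. Assume it is not, and that $\|w\|=1$. Let $\mathcal E$ be the algebra spanned by $G_v$ in $\operatorname{End}(\bigwedge^iK_v^N)$, with unit ball $\mathcal E_1$. The set $\varphi_v(Q_v^0)$ is Zariski dense, so its image contains a basis of $\mathcal E$. It therefore suffices to bound $\sup_{T\in\mathcal E_1}\|wTg\|$ from below. By the Cartan decomposition we may assume $g=a\in A_v$.

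The group $A_v$ acts nontrivially on the submodule $w\mathcal E$. Otherwise the kernel of the action of $\bG$ on $w\mathcal E$ would be infinite, hence all of $\bG$. Then $w$ would define a proper nonzero invariant subspace of $K_v^N$, contrary to irreducibility.

Let $p_\chi$ be the projection to the $A_v$-weight space of weight $\chi$. The decomposable unit vectors form a compact set. So there are $\chi\ne0$ and $T\in\mathcal E_1$ with $\|wTp_\chi\|\ge C^{-1}$, where $C$ is independent of $w$. Multiplying $T$ by representatives of the relative Weyl group and rescaling, we get the same statement for each Weyl conjugate of $\chi$. The relative root system is irreducible, so $0$ is an interior point of the convex hull of these conjugates. Hence we may choose the conjugate so that $|\chi(a)|_v\ge C^{-1}e^{\kappa|a|}$. Finally $\|wTa\|\ge C^{-1}|\chi(a)|_v\|wTp_\chi\|$.
\end{proof}

The next proof is a form of the marking argument of \cite{KM}.

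\begin{lem}\label{flags}
If $|g|\ge C(1+j+\dep(x))$, then for all $t\ge0$,
\[
\mu\{y\in Q^j:\dep(x\varphi(y)g)>t\}\le Ce^{-\alpha t}\mu(Q^j).
\]
\end{lem}

\begin{proof}
Put $\psi_W(y)=H_{x\varphi(y)g}(W)$. For $0\ne W\ne K^N$, Lemma \ref{expand} and \eqref{child} give
\[
\sup\nolimits_{Q^j}\psi_W\ge\exp\bigl(\kappa|g|-\dep(x)-C(j+1)\bigr)\ge1 .
\]
We attach a flag of subspaces of $K^N$ to each box in $Q^j$. The flag of $Q^j$ is $\{0,K^N\}$. For a smaller box $Q$, start with the flag of its parent. Add subspaces $W$ with $\sup_Q\psi_W<1$ for as long as this is possible while keeping a flag.

If $W$ is added at $Q$, then $\psi_W$ has supremum at least $1$ on the parent of $Q$, so $\sup_Q\psi_W\ge C^{-1}$. Let $0<\varepsilon\le1$. By \eqref{good}, the set $\{y\in Q:\psi_W(y)<\varepsilon\}$ has measure at most $C\varepsilon^\alpha\mu(Q)$. Along a nested sequence of boxes fewer than $N$ subspaces are added. So the union of all these exceptional sets has measure at most $CN\varepsilon^\alpha\mu(Q^j)$.

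Let $y$ lie outside this union. Let $0=W_0\subset\dots\subset W_l=K^N$ be the eventual flag of the boxes containing $y$. Then $\varepsilon\le\psi_{W_i}(y)\le1$. Any other subspace $U$ comparable with all the $W_i$ was never added, so $\psi_U(y)\ge1$ by continuity. For an arbitrary subspace $W$ put $U_i=W\cap W_i$. Since $W_{i-1}\subset U_i+W_{i-1}\subset W_i$, inequality \eqref{submod} gives, at the point $y$,
\[
\varepsilon\,\psi_{U_{i-1}}\le\psi_{U_i+W_{i-1}}\psi_{U_{i-1}}\le\psi_{U_i}\psi_{W_{i-1}}\le\psi_{U_i}.
\]
Thus $\psi_W(y)\ge\varepsilon^N$. Take $\varepsilon=e^{-t/N}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nd}]
Given $x\in G$, cocompactness provides a $g$ with $|g|=O(1+\dep(x))$ to which Lemma \ref{flags} applies with $j=0$. Hence $\dep(x\varphi(y)g)\le C$ for some $y\in Q^0$, and so $h(x\varphi(y)g)\le C$. This proves
\begin{equation}\label{hdep}
h(x)\le C(1+\dep(x)).
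\end{equation}

Let $\nu_D$ be the image under $\varphi$ of normalised Haar measure on $Q^j$, where $j=\lceil C'D\rceil$ and $C'$ is a large constant. On $Q^j$ we have $\|\pi(\varphi_v(y_v))-1\|\le C2^{-j}$. By \eqref{norm}, the matrices $\pi(z^{-1}\varphi(y)z)$ are uniformly bounded for $|z|\le D$. Since $\pi$ is proper, (a) follows. Part (b) follows from \eqref{deph}, Lemma \ref{flags} and \eqref{hdep}, if $L_0$ is large.

For (c), choose unit vectors $w_v\in K_v^N$ with $\|w_vx_v\|\ge1$. They exist because $\det\pi(x_v)=1$. Put $\psi(y)=\prod_{v\in S}\|w_vx_v\varphi_v(y_v)g_v\|^{e_v}$. For large $L_0$, Lemma \ref{expand} and \eqref{child} give $\sup_{Q^j}\psi\ge e^{\kappa|g|/2}$. If $\delta$ is small and $|x\varphi(y)g|\le\delta|g|$, then $\psi(y)\le Ce^{\kappa|g|/4}$ by \eqref{norm}. Now apply \eqref{good}.
\end{proof}

\section{Random rays}

Let $\Omega=\{g\in G:|g|\le1\}$, a compact neighbourhood of $1$. ``Uniform'' refers to Haar measure on $G$, which is bi-invariant. For $\bg=(g_0,\dots,g_m)$ write $\diam\bg=\diam\{g_io\}$. Equivariance refers to the diagonal left action on $G^{m+1}$.

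\begin{lem}\label{equiv}
There is $L\ge1$ with the following property. Let $0\le m\le r-1$, let $\gamma_0,\dots,\gamma_m\in\Gamma$, put $D=1+\diam\{\gamma_io\}$, and let $u\ge LD$. Let $\Theta:G^{m+1}\to X$ be Borel and $G$-equivariant, with $d(\Theta(\bg),g_0o)\ge u-\diam\bg$ for all $\bg$. If the $g_i$ are independent and uniform in $\gamma_i\Omega$, then for all $t\ge0$ and $c\in X$,
\[
\PP[h(\Theta(\bg))>t]\le Ce^{-\alpha t},\qquad \PP[d(\Theta(\bg),c)\le\delta u]\le Ce^{-\alpha u}.
\]
\end{lem}

\begin{proof}
Write $g_i=xz_i$ with $z_0=1$. This change of variables preserves Haar measure. Put $p_z=\Theta(z_0,\dots,z_m)$, so that $\Theta(\bg)=xp_z$. Let $\Omega'=\{g:|g|\le1+C_0\}$ and
\[
R_z=\{x:xz_i\in\gamma_i\Omega\text{ for all }i\},\qquad R'_z=\{x:xz_i\in\gamma_i\Omega'\text{ for all }i\}.
\]
Put $D'=D+1+C_0$ and $\nu=\nu_{D'}$. Suppose $R_z\ne\emptyset$, so that $|z_i|\le D'$. If $\omega\in\supp\nu$ and $x\omega\in R_z$, then $x\in R'_z$, by Proposition \ref{nd}(a) and the identity $xz_i=x\omega z_i\,(z_i^{-1}\omega z_i)^{-1}$. For a Borel set $B\subset X$, right invariance therefore gives
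\begin{equation}\label{avg}
\int_{R_z}1_B(xp_z)\,dx=\iint1_{R_z}(x\omega)1_B(x\omega p_z)\,d\nu(\omega)\,dx\le\int_{R'_z}\nu\{\omega:x\omega p_z\in B\}\,dx .
\end{equation}

Choose $g\in G$ with $d(go,p_z)\le C$. If $L$ is large then $|g|\ge u/2\ge L_0D'$. Also $h(x)\le D'$ on $R'_z$. For $B=\{h>t\}$, the last integrand in \eqref{avg} is at most $Ce^{-\alpha t}$ by Proposition \ref{nd}(b). For $B$ the closed ball of radius $\delta u$ about $c$, choose $g_c\in G$ with $d(g_co,c)\le C$ and apply Proposition \ref{nd}(c) to $g_c^{-1}x$. For small $\delta$ and large $L$ this bounds the integrand by $Ce^{-\alpha u}$.

Now integrate \eqref{avg} over $z$ and divide by $\vol(\Omega)^{m+1}$. The lemma follows because $\int\vol(R'_z)\,dz=\vol(\Omega')^{m+1}$.
\end{proof}

Taking $m=0$ and $\Theta(g)=gp$, we obtain for $g$ uniform in $\Omega$ and every $p\in X$
\begin{equation}\label{onepoint}
\PP[h(gp)>t]\le Ce^{-\alpha t}.
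\end{equation}
(The case $d(o,p)<L$ is trivial.)

Give $\partial X$ the angular metric $\angle$ and the Borel structure of the cone topology. It is a spherical building of dimension $r-1$, and in particular CAT(1) \cite{KL}. Let $\Delta^m$ be the standard ordered simplex. A family of maps on simplices, indexed by tuples, is \emph{compatible with faces} if restricting to a face gives the map of the corresponding subtuple.

\begin{lem}\label{directions}
For $0\le m\le r-1$ and $\bg\in G^{m+1}$ there are $C$-Lipschitz maps $\xi_\bg:\Delta^m\to\partial X$, compatible with faces, such that $\bg\mapsto\xi_\bg(y)$ is Borel and equivariant for each $y$.
\end{lem}

\begin{proof}
For $m=0$ put $\xi_g=g\xi_*$, with $\xi_*\in\partial X$ fixed. For the inductive step it suffices to treat $g_0=1$ and extend equivariantly. The faces define a $C$-Lipschitz map $f:\partial\Delta^m\to\partial X$.

The type map from $\partial X$ to the model chamber is $1$-Lipschitz, and the model chamber has dimension $r-1>m-1$. So the $2\varepsilon$-neighbourhood of the set of types of points $f(y)$ has volume $O(\varepsilon)$. Fix $\varepsilon$, independently of $\bg$, so small that this neighbourhood cannot be the whole chamber. Fix a finite ordered set $\Xi\subset\partial X$ whose opposite types are $\varepsilon$-dense in the chamber. Then for some $\eta\in\Xi$, the type opposite to that of $\eta$ is at distance at least $\varepsilon$ from the type of every $f(y)$. Looking at the antipode of $\eta$ in an apartment containing $\eta$ and $f(y)$, we get
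\[
\angle(\eta,f(y))\le\pi-\varepsilon\quad\text{for all }y\in\partial\Delta^m .
\]
Take the first $\eta\in\Xi$ satisfying this inequality. Send the barycentre of $\Delta^m$ to $\eta$, and cone off $f$ along the unique geodesics from $\eta$. By CAT(1) comparison the result is Lipschitz, with constant depending only on $\varepsilon$ and the Lipschitz constant of $f$.

The function $\angle$ is lower semicontinuous in the cone topology \cite[II.9.5]{BH}, and the inequality can be tested on a countable dense set of $y$. So $\eta$ is a Borel function of $\bg$. The point dividing a geodesic of length less than $\pi$ in a given ratio is characterised by its distances to the endpoints. As a function of the endpoints it has Borel graph, and is therefore Borel.
\end{proof}

A \emph{labelled complex} is a countable simplicial complex $\Sigma$ of dimension at most $r-1$, with ordered vertices and an element $\gamma_v\in\Gamma$ for each vertex $v$. For a simplex $\sigma$ put $D_\sigma=1+\diam\{\gamma_vo:v\in\sigma\}$. Let $|y-y'|_\sigma$ be the distance in $\sigma$ regarded as a standard simplex.

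\begin{prop}\label{rays}
For each labelled complex there is a random map $\Phi:\Sigma\times[0,\infty)\to X$ with the following properties.
\begin{enumerate}
\item[(i)] For $y,y'\in\sigma$ and each vertex $v$ of $\sigma$, we always have
\begin{gather*}
d(\Phi(y,u),\Phi(y',u'))\le C(D_\sigma+u)|y-y'|_\sigma+|u-u'|,\\
d(\Phi(y,u),\gamma_vo)\le u+3D_\sigma .
\end{gather*}
\item[(ii)] For $y\in\sigma$, $u\ge LD_\sigma$, $t\ge0$ and $c\in X$,
\[
\PP[h(\Phi(y,u))>t]\le Ce^{-\alpha t},\qquad\PP[d(\Phi(y,u),c)\le\delta u]\le Ce^{-\alpha u}.
\]
\item[(iii)] There are independent random variables $g_v$, one for each vertex, such that $\Phi$ on $\sigma\times[0,\infty)$ depends only on those with $v\in\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose the $g_v$ independently and uniformly in $\gamma_v\Omega$. For a simplex $\sigma$, let $\bg$ be the tuple at its vertices. Let $b_\bg:\sigma\to X$ be the straight simplex on the points $g_vo$, obtained by iterated geodesic coning from the first vertex. It is equivariant, continuous in $\bg$ and compatible with faces. It is $C\diam\bg$-Lipschitz and stays within $\diam\bg$ of each $g_vo$.

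Let $\ray(p,\xi,u)$ be the point at distance $u$ on the ray from $p$ to $\xi\in\partial X$. This map is continuous for the cone topology, and by \cite[II.8--9]{BH},
\[
d(\ray(p,\xi,u),\ray(p',\xi',u'))\le d(p,p')+u\,\angle(\xi,\xi')+|u-u'|.
\]
Put $\Phi(y,u)=\ray(b_\bg(y),\xi_\bg(y),u)$ for $y\in\sigma$. Then (i) and (iii) hold, and (ii) is Lemma \ref{equiv}.
\end{proof}

\section{Linear divergence}

\begin{proof}[Proof of Theorem \ref{A}]
Assume $a\ne b$. Put $n=1+d(ao,bo)$ and $\rho=d(co,\{ao,bo\})$. By \cite{LMR} it suffices to find a path of length $O(n)$ whose image in $X$ stays at distance at least $\rho/C$ from $co$, when $\rho$ exceeds a large constant. For smaller $\rho$ the ball in the theorem is empty if $C$ is large.

Apply Proposition \ref{rays} to one edge $[0,1]$ with labels $a,b$. Consider the path in $[0,1]\times[0,\infty)$ with successive corners
\[
(0,0),\quad(0,Ln),\quad(1,Ln),\quad(1,0).
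\]
By (i) we can subdivide it by $O(n)$ deterministic points $(y_i,u_i)$ so that consecutive $u_i$, and consecutive images $p_i=\Phi(y_i,u_i)$, are at distance at most $1$. We can also arrange that for each integer $j\ge0$, at most $C(j+1)$ of the $u_i$ lie in $[j,j+1)$.

Put $t_i=h(p_i)$ and $s_i=\max(\rho,u_i)$. We have $\PP[t_i>t]\le Ce^{-\alpha t}$, by (ii) if $u_i\ge L$ and by (i) otherwise. So $\sum t_i\le Cn$ with probability at least $1/2$. Call $i$ \emph{bad} if $t_i>\sqrt{s_i}$, or if $u_i\ge\rho/8$ and $d(p_i,co)\le\delta u_i$. The probability that some $i$ is bad is at most
\[
C\sum_{j\ge0}(j+1)e^{-\alpha\sqrt{\max(\rho,j)}}+C\sum_{j\ge\rho/8-1}(j+1)e^{-\alpha j}.
\]
This is less than $1/2$ for large $\rho$, whatever $n$ is. Fix an outcome with $\sum t_i\le Cn$ and no bad index.

By (i), $d(p_i,\{ao,bo\})\le4u_i+3$. So $d(p_i,co)\ge\rho/2-3$ when $u_i<\rho/8$. Hence $d(p_i,co)\ge s_i/C$ for all $i$.

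Choose $\gamma_i\in\Gamma$ with $d(\gamma_io,p_i)=t_i$. Join $a$, the successive $\gamma_i$, and $b$ by word geodesics. The first and last have bounded length. By \cite{LMR}, the one from $\gamma_i$ to $\gamma_{i+1}$ has length at most $C(1+t_i+t_{i+1})$. So the total length is $O(n)$, and the image in $X$ of this geodesic stays within $C\sqrt{s_i}$ of $p_i$. Since $s_i\ge\rho$ is large, the whole path stays at distance at least $\rho/C$ from $co$.
\end{proof}

\section{Asymptotic cones}

\begin{proof}[Proof of Theorem \ref{C}]
Let $Z$ be defined by an ultrafilter $\mathcal U$ and scales $s_n$, and let $X_{\mathcal U}$ be the corresponding cone of $X$. By \cite{LMR}, $Z$ is bi-Lipschitz equivalent to the closed set of points $[x_n]\in X_{\mathcal U}$ with $\lim_{\mathcal U}h(x_n)/s_n=0$. We identify it with this set.

Let $B=[0,1]^m$ and let $f:\partial B\to Z$ be continuous. Take a Whitney triangulation $\Sigma$ of the open cube. It is locally finite, and each simplex $\sigma$ is uniformly bi-Lipschitz to a standard simplex scaled by $d(\sigma,\partial B)$. For each vertex $v$ choose a nearest point $\bar v\in\partial B$ and write $f(\bar v)=[\gamma_v^no]$. By uniform continuity there is a continuous $\tau:B\to[0,\infty)$, vanishing exactly on $\partial B$, with
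\[
\tau(y)>\diam\{f(\bar v):v\text{ a vertex of }\sigma\}\quad\text{whenever }y\in\sigma .
\]
If $f$ is $\lambda$-Lipschitz, take $\tau=C\lambda\,d(\cdot,\partial B)$. Let $\Phi_n$ be the random map for the labels $\gamma_v^n$, and put $F_n(y)=\Phi_n(y,Ls_n\tau(y))$. For each $y$ in the open cube, Proposition \ref{rays}(ii) applies to $F_n(y)$ for $\mathcal U$-almost all $n$.

We may assume $E\neq\emptyset$. Choose a dense sequence $(x_i)$ in the open cube and a dense sequence $c_j=[c_j^n]$ in $E$. For each $n$, consider the pairs $i,j\le\log s_n$ for which (ii) applies to $F_n(x_i)$ and $s_n\tau(x_i)\ge\sqrt{s_n}$. With probability at least $1-C(\log s_n)^2e^{-\alpha\sqrt{s_n}}$, all these pairs satisfy
\[
h(F_n(x_i))\le\sqrt{s_n},\qquad d(F_n(x_i),c_j^n)\ge\delta Ls_n\tau(x_i).
\]
Fix such an outcome whenever $s_n$ is large, and put $F(y)=[F_n(y)]$. By (i), for $y,y'\in\sigma$ and a vertex $v$ of $\sigma$,
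\[
d(F(y),F(y'))\le C\tau(y)|y-y'|_\sigma+L|\tau(y)-\tau(y')|,\qquad d(F(y),f(\bar v))\le C\tau(y).
\]
So $F$ extends $f$ continuously, and it is $C\lambda$-Lipschitz in the Lipschitz case. For all $i,j$ we have $F(x_i)\in Z$ and $d(F(x_i),c_j)\ge\delta L\tau(x_i)$. By continuity, $F(y)\in Z$ and $d(F(y),E)\ge\delta L\tau(y)>0$ throughout the open cube.

For the last assertion we may assume by homogeneity that $z=[o]$. Let $\mathcal F\subset X$ be an $r$-flat through $o$. Apply \eqref{onepoint} and the Borel--Cantelli lemma to the points of a lattice in $\mathcal F$. For almost every $g\in\Omega$ this gives $h(gp)=O(\log(2+d(o,p)))$ on $\mathcal F$. So $Z$ contains an $r$-flat through $z$.

By \cite{KL}, $X_{\mathcal U}$ is a Euclidean building of rank $r$. Its space of directions at $z$ is a spherical building of dimension $r-1$. The directions of our flat form an apartment of it, and hence a retract. Compose the direction map on $Z\setminus\{z\}$ with this retraction. We get a continuous map to $S^{r-1}$ that is a homeomorphism on the unit sphere of the flat. So that sphere is not null-homotopic in $Z\setminus\{z\}$.
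\end{proof}

\section{Polynomial extensions}

From now on $r\ge3$. We use two elementary tools. The first is the following statement.
\begin{itemize}
\item[$(*)$] For $1\le j\le m\le r-1$ and each $\lambda$ there is $\lambda'$ such that every $\lambda$-Lipschitz map $\partial\Delta^j\to Y^{(m)}$ has a $\lambda'$-Lipschitz extension $\Delta^j\to Y^{(m)}$.
\end{itemize}
Indeed $Y^{(m)}$ is $(m-1)$-connected, and simplicial approximation on a subdivision depending only on $\lambda$ reduces the claim to finitely many maps modulo $\Gamma$.

The second is the \emph{$n$-th edgewise subdivision} \cite{EG}. Identify $\Delta^m$ with $\{0\le x_1\le\dots\le x_m\le1\}$, and cut it along the hyperplanes $x_i\in\frac1n\mathbb Z$ and $x_i-x_j\in\frac1n\mathbb Z$. This gives $n^m$ simplices, each similar to the original with ratio $1/n$, and each vertex lies in boundedly many of them. The subdivision is compatible with faces. It refines the $n'$-th one when $n'$ divides $n$.

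The next proof repeatedly halves a scale, in the spirit of the passage from asymptotic cones to polynomial filling bounds in \cite{Ri}.

\begin{prop}\label{poly}
There is $p$ such that for $1\le m\le r-1$ and $\lambda\ge2$, every $\lambda$-Lipschitz map $f_0:\partial\Delta^m\to Y^{(m)}$ has a $\lambda^p$-Lipschitz extension $\Delta^m\to Y^{(m)}$.
\end{prop}

\begin{proof}
We first show that there are $\varepsilon,H_0>0$ for which the following holds.

\smallskip
\emph{Claim. Let $\Lambda\ge H\ge H_0$. Let $f:\Delta^m\to X$ be $\Lambda$-Lipschitz, with $h\circ f\le H$ everywhere and $h\circ f\le\varepsilon H$ on $\partial\Delta^m$. Then there is a $C\Lambda$-Lipschitz map $f'$ with the same boundary values and $h\circ f'\le H/2$.}
\smallskip

We will take $\varepsilon<1$ and $H_0\ge1/\varepsilon$. Let $\Sigma$ be the $n$-th edgewise subdivision, with $n=\lceil\Lambda/(\varepsilon H)\rceil$. Label each vertex $v$ so that $\gamma_vo$ is a nearest orbit point to $f(v)$. Then $D_\sigma\le C_1H$ for all $\sigma$, and $D_\sigma\le C_1\varepsilon H$ for $\sigma\subset\partial\Delta^m$, with $C_1$ independent of $\varepsilon$. Put $u_0=LC_1H$ and restrict $\Phi$ to
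\[
(\partial\Delta^m\times[0,u_0])\cup(\Delta^m\times\{u_0\}).
\]
Attach the geodesic homotopy from $f|_{\partial\Delta^m}$ to $\Phi(\cdot,0)|_{\partial\Delta^m}$. Rescale $[0,u_0]$ to $[0,1]$ and identify the resulting domain with $\Delta^m$ by a fixed bi-Lipschitz map that is the identity on the boundary. By Proposition \ref{rays}(i), this gives a $C\Lambda/\varepsilon$-Lipschitz map $f'$ with the same boundary values as $f$.

On the homotopy and on $\partial\Delta^m\times[0,\varepsilon u_0]$ we have $h\circ f'\le C_2\varepsilon H$, with $C_2\ge1$ independent of $\varepsilon$. Fix $\varepsilon=1/(2C_2)$. The rest of the domain is covered by the pieces $\sigma\times\{u_0\}$ and, for $\sigma\subset\partial\Delta^m$, the pieces $\sigma\times[\varepsilon u_0,u_0]$. Proposition \ref{rays}(ii) applies at every point of these pieces.

By (i), each piece contains a deterministic set of at most $C$ points whose image is always $H/4$-dense in the image of the piece. The event that $h\circ\Phi>H/4$ at one of these points has probability at most $Ce^{-\alpha H/4}$. By (iii), each such event is independent of the family of all but boundedly many of the others. For large $H_0$, the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS} gives an outcome in which none occurs. This proves the claim.

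The function $h$ is bounded on $\iota(Y)$, so we may assume it is at most $\varepsilon H_0$ there. The geodesic cone on $\iota\circ f_0$ from a point of its image is $C\lambda$-Lipschitz, and $h\le C\lambda$ on it. Apply the claim $O(\log\lambda)$ times. We obtain a $\lambda^C$-Lipschitz extension $f$ of $\iota\circ f_0$ with $h\circ f\le H_0$.

Finally take the $\lceil\lambda^C\rceil$-th edgewise subdivision. Keep $f_0$ on the boundary. Send each interior vertex $v$ to $\gamma y_0$, where $\gamma o$ is a nearest orbit point to $f(v)$. Adjacent vertices have images at bounded distance. Extend over the remaining simplices by $(*)$, in order of dimension.
\end{proof}

Induction on $m$ gives the following, after increasing $p\ge1$.

\begin{cor}\label{simplices}
For $0\le m\le r-1$ and $\gamma_0,\dots,\gamma_m\in\Gamma$ there are maps $\Delta^m\to Y^{(m)}$, compatible with faces, that send the $i$-th vertex to $\gamma_iy_0$ and are $(2+\diam\{\gamma_io\})^p$-Lipschitz.
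\end{cor}

\section{Sharp fillings}

In this section constants may depend on $R$. Volumes of Lipschitz maps are counted with multiplicity. Put $q=2p$.

\begin{prop}\label{replace}
Let $M$ be a finite simplicial complex of dimension $m\le r-1$ with $|M|$ simplices, and let $M_0$ be a nonempty subcomplex of smaller dimension. Let $f_0:M_0\to Y$ be simplicial. Suppose that $f:M^{(0)}\to X$ agrees with $\iota\circ f_0$ on $M_0^{(0)}$ and sends adjacent vertices to points at distance at most $R$. Give each $m$-simplex $\tau$ a weight $a_\tau\ge0$. Then $f_0$ has a cellular extension $F:M\to Y$, Lipschitz on each simplex, with
\[
\sum_\tau a_\tau\vol(F|_\tau)\le C\sum_\tau a_\tau .
\]
If $c\in Y$ and $\rho=d(c,f_0(M_0))\ge C\log^q(2+|M|)$, then $F$ can also be chosen to avoid $B(c,\delta\rho)$.
\end{prop}

\begin{proof}
We factor through the nerve of a Whitney cover, as in \cite{LS,Y}. A random labelling takes the place of the Federer--Fleming deformation.

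\smallskip
\emph{Step 1: a random simplicial map $\ell:M\to\Sigma$.}
The space $X$ has finite Assouad--Nagata dimension \cite{LS}. That is, for every $n>0$ it has a cover by sets of diameter at most $Cn$ such that each set of diameter at most $n$ meets at most $C$ of them. Put $A=f(M_0^{(0)})$ and $s(x)=1+d(x,A)$, so that $h\le Cs$. For $n=1,2,4,\dots$, intersect the members of the cover at scale $n$ with $\{n\le s<2n\}$. The nonempty intersections form a cover $(B_i)$ of $X$. Let $n_i$ be the scale of $B_i$. Choose $\gamma_i\in\Gamma$ with $d(\gamma_io,B_i)\le Cn_i$, and put
\[
\theta_i(x)=\max\{0,\,1-4d(x,B_i)/n_i\}.
\]
If $\theta_i(x)>0$ then $3n_i/4<s(x)<9n_i/4$. So at most $C$ of the $\theta_i$ are nonzero at any point.

For a simplex $\tau$ of $M$, let $s_\tau$ be the minimum of $s\circ f$ on its vertices. Let $I(\tau)$ be the set of $i$ such that $\theta_i\circ f>0$ at some vertex of $\tau$. For $i\in I(\tau)$ and each vertex $x$ of $\tau$,
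\begin{equation}\label{whitney}
|I(\tau)|\le C,\qquad s_\tau/C\le n_i\le Cs_\tau,\qquad d(\gamma_io,f(x))\le Cs_\tau .
\end{equation}
Let $\Sigma$ be the complex whose simplices are the subsets of the sets $I(\tau)$ with at most $m+1$ elements. Order its vertices and label them by the $\gamma_i$. It has at most $C|M|$ simplices.

For the vertices $i$ of $\Sigma$ choose independent uniform variables $U_i\in(0,1)$. For a vertex $x$ of $M$, let $\ell(x)$ be the almost surely unique $i$ maximising $\theta_i(f(x))+U_i$. Some $\theta_i(f(x))$ equals $1$, so $\theta_{\ell(x)}(f(x))>0$. Thus $\ell$ defines a simplicial map $M\to\Sigma$.

Suppose the vertices $x_0,\dots,x_m$ of $\tau$ receive given distinct values $i_0,\dots,i_m$. Then for $1\le j\le m$,
\[
(\theta_{i_0}-\theta_{i_j})(f(x_j))\le U_{i_j}-U_{i_0}\le(\theta_{i_0}-\theta_{i_j})(f(x_0)).
\]
Given $U_{i_0}$, this confines each $U_{i_j}$ to an interval of length at most $C/s_\tau$. There are boundedly many choices of $i_0,\dots,i_m$, so
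\begin{equation}\label{rare}
\PP[\dim\ell(\tau)=m]\le Cs_\tau^{-m}.
\end{equation}

\smallskip
\emph{Step 2: a random map $\Psi:\Sigma\to Y$.}
Put $n_\sigma=\min_{i\in\sigma}n_i$. By \eqref{whitney}, $D_\sigma\le Cn_\sigma$. Let $u:\Sigma\to\mathbb R$ be affine on simplices with $u(i)=L'n_i$. Choose the constant $L'$ so that $u\ge LD_\sigma$ on every $\sigma$. Take $\Phi$ from Proposition \ref{rays}, independently of the $U_i$, and put $\bar\Phi(y)=\Phi(y,u(y))$. On $\sigma$, the function $u$ is comparable to $n_\sigma$ and $\bar\Phi$ is $Cn_\sigma$-Lipschitz. Moreover
\begin{equation}\label{nearA}
d(\bar\Phi(y),A)\le Cu(y).
\end{equation}

Cut the interior of each simplex $\sigma$ by its $n_\sigma$-th edgewise subdivision. For a face $\sigma'$ of $\sigma$, the ratio $n_{\sigma'}/n_\sigma$ is a bounded positive integer. So we get a regular cell complex whose cells are simplices with boundedly subdivided boundaries. Subdivide each cell, in order of dimension, by coning its boundary from its barycentre. This gives a triangulation $\Sigma'$ in which $\sigma$ consists of at most $Cn_\sigma^{\dim\sigma}$ simplices of diameter at most $C/n_\sigma$.

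For each vertex $y$ of $\Sigma'$ put $t_y=h(\bar\Phi(y))$. Let $\beta_y$ be the first element, in a fixed enumeration of $\Gamma$, with $d(\beta_yo,\bar\Phi(y))=t_y$. Order the vertices of $\Sigma'$ and apply Corollary \ref{simplices} to the $\beta_y$. This defines a cellular map $\Psi:\Sigma\to Y$. On a simplex of $\Sigma'$, regarded as a standard simplex, it is $C(1+\max t_y)^p$-Lipschitz, the maximum being over the vertices of that simplex.

The $t_y$ have uniform exponential tails by Proposition \ref{rays}(ii). So each $m$-simplex of $\Sigma'$ has bounded expected volume under $\Psi$, and $\EE\vol(\Psi|_\sigma)\le Cn_\sigma^m$ for each $m$-simplex $\sigma$ of $\Sigma$. If $\dim\ell(\tau)<m$, then $\Psi\circ\ell|_\tau$ has volume zero. By independence, \eqref{whitney} and \eqref{rare}, we get $\EE\vol(\Psi\circ\ell|_\tau)\le C$ for every $m$-simplex $\tau$. Hence, with probability at least $2/3$,
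\begin{equation}\label{volume}
\sum a_\tau\vol(\Psi\circ\ell|_\tau)\le C\sum a_\tau .
\end{equation}

\smallskip
\emph{Step 3: avoiding the ball.}
Suppose $c$ is given with $\rho\ge C\log^q(2+|M|)$. In particular $\rho$ is large, so $d(\iota c,A)\ge\rho/C$. By \eqref{nearA} there is a constant $\eta>0$ such that $u(y)<\eta\rho$ implies $d(\bar\Phi(y),\iota c)\ge\rho/C$.

Put $\rho_y=\max(\rho,u(y))$. Call a vertex $y$ of $\Sigma'$ \emph{bad} if $t_y>\rho_y^{1/q}$, or if $u(y)\ge\eta\rho$ and $d(\bar\Phi(y),\iota c)\le\delta u(y)$. This has probability at most $C\exp(-\alpha\rho_y^{1/q})$. So the probability that some vertex is bad is at most
\[
C|M|\sup_{n\ge1}\,n^m\exp\bigl(-\alpha\max(\rho,n)^{1/q}\bigr)\le C|M|\exp\bigl(-\tfrac\alpha2\rho^{1/q}\bigr)<\tfrac13 .
\]

Fix an outcome with \eqref{volume} and no bad vertex. Then $d(\bar\Phi(y),\iota c)\ge\rho_y/C$ for every vertex $y$. The numbers $\rho_y$ at adjacent vertices are comparable, and $p/q=1/2$. So $\iota\circ\Psi$ maps each simplex of $\Sigma'$ containing $y$ to within $C\sqrt{\rho_y}$ of $\bar\Phi(y)$. Since $\rho$ is large and $\iota$ is Lipschitz, $\Psi$ avoids $B(c,\rho/C)$. If no $c$ is given, fix any outcome with \eqref{volume}.

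\smallskip
\emph{Step 4: boundary values.}
Suppose $\tau$ has a vertex $x\in M_0$. Then $s_\tau=1$, so the scales $n_i$ for $i\in I(\tau)$ are bounded, and so are the $t_y$ for $y\in\ell(\tau)$. Hence $\Psi\circ\ell|_\tau$ is $C$-Lipschitz and stays within $C$ of $f_0(x)$.

Put $F=f_0$ on $M_0$, and $F=\Psi\circ\ell$ on the simplices disjoint from $M_0$. Extend cellularly over the other simplices by $(*)$, in order of dimension. Each of these is mapped with bounded volume into a bounded neighbourhood of $f_0(M_0)$. So $F$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(1) Let $z\ne0$, and let $w=\sum w_\tau\tau$ be a chain in $X_R$ with $\partial w=z$. Apply Proposition \ref{replace} with $M=\supp w$, $M_0=\supp z$, $f_0$ the inclusion, and $a_\tau=|w_\tau|$. The cellular chain $F_\#w$ has boundary $z$ and is supported in $F(M)$. The coefficients of $F_\#\tau$ are degrees, so the area formula gives $\|F_\#\tau\|\le C\vol(F|_\tau)$. Hence $\|F_\#w\|\le C\|w\|$.

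(2) The space $X$ is bi-Lipschitz homeomorphic to a simplicial complex $T$ of bounded valence. (For the symmetric factor, lift a triangulation of a compact quotient manifold.) CAT(0) spaces satisfy the Euclidean isoperimetric inequality \cite{G,W}. By the deformation theorem \cite[Section 10.3]{E}, a simplicial $k$-cycle in $T$ of norm $V$ therefore bounds a simplicial chain of norm at most $CV^{(k+1)/k}$.

Move $\iota$ a bounded distance to a cellular map $\iota':Y\to T$ that is uniformly Lipschitz on simplices. Fix $R$ large. Then $T\subset X_R$, and $z$ is homologous in $X_R$ to $\iota'_\#z$ by a chain of norm at most $C\|z\|$. The chain homotopy is built simplex by simplex, by coning inside sets of bounded diameter. Thus $z$ bounds a chain $w$ in $X_R$ with $\|w\|\le C\|z\|^{(k+1)/k}$. Apply the proof of (1) to $w$. Since $|M|\le C\|z\|^2$, the last assertion of Proposition \ref{replace} gives the avoidance of $B(c,\delta\rho)$.

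(3) By cocompactness we may take $c=y_0$. Let $\mathcal F$ be a $(k+1)$-flat through $o$, and let $P\subset\mathcal F$ be a regular simplex of large integer side $n$ centred at $o$. Take the $n$-th edgewise subdivision of $\partial P$. By \eqref{onepoint} there is $g\in\Omega$ for which the numbers $t_y=h(gy)$ at its vertices satisfy
\[
\sum_y(1+t_y)^{pk}\le Cn^k,\qquad\max_yt_y\le C\log n .
\]
Apply Corollary \ref{simplices} to nearest orbit points of the $gy$. We get a cellular map $\psi:\partial P\to Y$ such that $\iota\circ\psi$ is within $C\log^pn$ of the map $y\mapsto gy$. The cycle $z=\psi_\#[\partial P]$ has norm at most $Cn^k$ and lies outside $B(y_0,n/C)$.

Compose $\iota$ with the nearest point projection to $g\mathcal F$. This Lipschitz map takes $z$ to a cycle with winding number $\pm1$ about each point of the simplex concentric with $gP$ of side $n/2$. The image of any filling of $z$ covers that simplex, so $\FV_Y(z)\ge n^{k+1}/C$. Take $n=\lceil C\rho\rceil$.

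(4) Take an edge loop of length $n$ in $Y$. Join the image in $X$ of its first vertex to the images of the others by geodesics, and cut each geodesic into $n$ equal parts. By convexity of the metric, this gives a triangulated disc $M$ with $O(n^2)$ triangles and a map $f$ as in Proposition \ref{replace}, with $M_0=\partial M$ and $R$ bounded. So the loop bounds a Lipschitz disc of area $O(n^2)$ in $Y$. Lipschitz and combinatorial filling areas are equivalent \cite{Br}, so the Dehn function is at most quadratic. It is at least quadratic because $\Gamma$ is not hyperbolic, by Theorem \ref{A}.
\end{proof}

\end{document}
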